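# Efimov's geometric law for three-body Schrödinger operators with short-range potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efimov predicted in 1970 that the bound-state energies of three resonantly interacting particles in $\mathbb R^3$ form an asymptotically geometric sequence. For short-range potentials, only the leading term of the eigenvalue counting function was known. We prove the geometric law, with an exponentially small relative error, for bounded potentials that are $O(|x|^{-2-\delta})$. We also identify the limiting eigenfunction. For arbitrary masses, we match the eigenvalues near zero one by one with those of a matrix Bessel operator, and obtain the counting asymptotics with a bounded remainder.

## 1. Introduction

### Setting

Consider three particles in $\mathbb R^3$ with masses $m_\alpha$ and positions $r_\alpha$. Put
$$x_1=\Big(\frac{2m_2m_3}{m_2+m_3}\Big)^{1/2}(r_2-r_3),\qquad y_1=\Big(\frac{2m_1(m_2+m_3)}{m_1+m_2+m_3}\Big)^{1/2}\Big(r_1-\frac{m_2r_2+m_3r_3}{m_2+m_3}\Big),$$
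and define $(x_2,y_2)$ and $(x_3,y_3)$ cyclically. Each pair is an orthonormal coordinate system on the relative configuration space $\mathbb R^6\ni X$. The Hamiltonian is
$$H=-\Delta+U,\qquad U(X)=\sum_{\alpha=1}^3V_\alpha(x_\alpha)+V_0(X),$$
where $V_0$ is an optional three-body potential. We assume throughout:

**(A1)** The potentials are real, with $|V_\alpha(x)|\le C(1+|x|)^{-2-\delta}$ for $\alpha=0,1,2,3$ and some $\delta>0$. Without loss of generality, $\delta<1/2$.

**(A2)** For $\alpha=1,2,3$ we have $h_\alpha=-\Delta+V_\alpha\ge0$ in $L^2(\mathbb R^3)$. At least two of the $h_\alpha$ are *resonant*, meaning that $h_\alpha f=0$ has a nonzero solution in $\dot H^1(\mathbb R^3)$.

Let $\mathcal R$ be the set of resonant indices. By the HVZ theorem, the essential spectrum of $H$ is $[0,\infty)$. Let $E_1\le E_2\le\dots$ be the negative eigenvalues, and $N(E)$ the number of them below $E$.

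### Previous results

Efimov [5] predicted, for three identical bosons, that
$$E_n/E_{n+1}\to e^{2\pi/s_0}\approx515,\qquad\text{where}\quad s_0\cosh\frac{\pi s_0}2=\frac8{\sqrt3}\sinh\frac{\pi s_0}6,\quad s_0>0. \tag{1.1}$$
See [9] for the physics. Yafaev [15] proved that there are infinitely many eigenvalues. Variational proofs are due to Ovchinnikov and Sigal [10] and Tamura [12]. The best quantitative result for short-range potentials is Sobolev's theorem [11],
$$N(E)=\mathcal U\,\big|\ln|E|\big|+o\big(\big|\ln|E|\big|\big),\qquad E\uparrow0. \tag{1.2}$$
Tamura [13] extended it to more general potentials, and Basti and Teta [3] to systems with two identical fermions. Formula (1.2) determines $E_n$ only up to a factor $e^{o(n)}$, so it does not give (1.1).

The geometric law has been proved for zero-range models: by Minlos and Faddeev [8], by Fermi, Ferretti and Teta [6] with a three-body hard core, and by Basti, Ferretti and Teta [2] within the Born–Oppenheimer approximation. Both [6] and the 2026 paper [2] point out that a rigorous derivation is lacking in the literature on short-range potentials. We give one.

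### The exponents

Define $\theta_{\alpha\beta}=\theta_{\beta\alpha}\in(0,\pi/2)$ by
$$\cos^2\theta_{12}=\frac{m_1m_2}{(m_1+m_3)(m_2+m_3)}$$
and cyclically. For an integer $\ell\ge0$ and $s\ge0$, let $\varphi_{\ell,s}$ solve
$$\varphi''=\Big(s^2+\frac{\ell(\ell+1)}{\cos^2\theta}\Big)\varphi,\qquad\varphi(0)=1,\quad\varphi(\pi/2)=0.$$
This function is positive, decreasing and convex on $[0,\pi/2)$. Set
$$k_{\ell,s}(\theta)=\frac{\varphi_{\ell,s}(\theta)}{|\varphi_{\ell,s}'(0)|\sin\theta\cos\theta}.$$
Let $Q_\ell(s)$ be the $\mathcal R\times\mathcal R$ matrix with zero diagonal and off-diagonal entries $(-1)^\ell k_{\ell,s}(\theta_{\alpha\beta})$.

Call $\ell$ *active* if $Q_\ell(s)$ has the eigenvalue $1$ for some $s=s_\ell\ge0$. Lemma 3 shows that $s_\ell$ is unique, that only finitely many $\ell$ are active, and that $\ell=0$ is active with $s_0>0$. For equal or nearly equal masses, no other $\ell$ is active. For equal masses and $|\mathcal R|=3$, the number $s_0$ is the one in (1.1).

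### New results

**Theorem A (geometric law).** *Suppose that only $\ell=0$ is active, as is the case for equal masses. Then there are $\kappa_*,\epsilon>0$ such that, with $\kappa_n=\kappa_*e^{-\pi n/s_0}$,*
$$E_n=-\kappa_n^2\big(1+O(e^{-\epsilon n})\big).$$
*In particular, $E_n/E_{n+1}\to e^{2\pi/s_0}$. Normalized eigenfunctions can be chosen so that*
$$\Big\|\Psi_n-\Big(\frac{2\sinh\pi s_0}{\pi s_0}\Big)^{1/2}\frac{\kappa_nK_{is_0}(\kappa_n|X|)}{|X|^2}\,\phi\Big(\frac X{|X|}\Big)\Big\|_{L^2(\mathbb R^6)}=O(e^{-\epsilon n}).$$
*Here $K_{is_0}$ is the Macdonald function, and the unit vector $\phi\in L^2(S^5)$ depends only on the masses and $\mathcal R$. For three identical particles, the same holds on the bosonic subspace.*

**Theorem B (all masses, rotation-invariant potentials).** *Suppose the potentials are rotation invariant. If $\ell$ is active and $s_\ell>0$, then the negative eigenvalues of angular momentum $\ell$, with each $(2\ell+1)$-fold multiplet listed once, satisfy*
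$$E_{\ell,n}=-c_\ell\,e^{-2\pi n/s_\ell}\big(1+O(e^{-\epsilon n})\big)$$
*for some $c_\ell,\epsilon>0$. There are only finitely many other negative eigenvalues.*

**Theorem C (all masses, all potentials).** *Let $S$ be the $M\times M$ diagonal matrix in which each active $s_\ell$ occurs $2\ell+1$ times. There are $\lambda<0$, $C,\epsilon>0$ and a self-adjoint realization $B$ of*
$$-\partial_\rho^2-\rho^{-1}\partial_\rho-S^2\rho^{-2}\quad\text{in }L^2((0,\infty),\rho\,d\rho;\mathbb C^M)$$
*with the following property. If $E_n'$ and $\tilde E_n$ are the $n$-th eigenvalues of $H$ and $B$ in $(\lambda,0)$, counted with multiplicity, then*
$$|E_n'-\tilde E_n|\le C|\tilde E_n|^{1+\epsilon}.$$
*Consequently,*
$$N(E)=\frac1{2\pi}\sum_{\ell\ \mathrm{active}}(2\ell+1)s_\ell\,\big|\ln|E|\big|+O(1). \tag{1.3}$$

No sign condition is imposed on the potentials. Critical mass ratios, where some $s_\ell=0$, are allowed, and so are zero-energy eigenstates of $H$.

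The hypothesis of Theorem A cannot simply be dropped. If $s_1>0$ in Theorem B, then infinitely many eigenvalues are degenerate. Together with (1.3), this shows that $E_n/E_{n+1}$ has no limit.

### Method

Barth and Bitter [1] proved that there is no Efimov effect in dimensions $d\ge4$. Building on Yafaev and on Vugalter and Zhislin [14], they treat a virtual level as a null vector in $\dot H^1$. They split off its explicit tail and use coercivity on its $\dot H^1$-orthogonal complement. This gives enough compactness at the threshold to make the spectrum finite.

For $d=3$ such compactness must fail on $\mathbb R^6$. We show that the same idea still gives compactness *on the spheres $|X|=\rho$, uniformly in $\rho$* (Lemma 5). This isolates finitely many channels and makes Efimov's hyperspherical picture rigorous.

A weighted Fredholm argument on a cylinder, in the spirit of [7], then produces the boundary condition for $B$. Finally, we approximately intertwine the resolvents of $H$ and $B$, and prove that the intertwining misses no bound states near zero.

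## 2. The two-body input

The resonant case of the next lemma is the three-dimensional version of [1, Section 3]. Let $V$ be a pair potential and put $q[w]=\int(|\nabla w|^2+V|w|^2)$. Set $\nu=1$ if $-\Delta+V$ is resonant, and $\nu=0$ otherwise.

**Lemma 1.** *The equation $(-\Delta+V)f=0$ has a solution $f=|x|^{-\nu}+\xi$, belonging to $W^{2,p}_{\rm loc}$ for all $p<\infty$, such that*
$$|\xi|+|x||\nabla\xi|\le C|x|^{-\nu-\delta},\qquad\int_{|x|<R}|x|^4|\nabla^2\xi|^2\le CR^{3-2\nu-2\delta}\quad(R\ge1). \tag{2.1}$$
*Every $w\in\dot H^1$ can be written as $w=zf+w_1$, with $z\in\mathbb C$ and $z=0$ if $\nu=0$, so that*
$$q[w]\ge c\|\nabla w_1\|^2. \tag{2.2}$$

*Proof.* By Hardy's inequality and Rellich's theorem, $|V|^{1/2}:\dot H^1\to L^2$ is compact. Thus the nonnegative form $q$ is represented on $\dot H^1$ by the identity plus a compact operator. It is therefore coercive on the orthogonal complement of its kernel.

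Suppose $|F|\le(1+|x|)^{-2-a}$. Its Newton potential $(-\Delta)^{-1}F$ is $O(|x|^{-a})$ if $0<a<1$. It equals $(4\pi|x|)^{-1}\int F+O(|x|^{-a})$ if $1<a<2$.

A solution $f$ that is $O(|x|^{-a})$ for some $a>0$ satisfies $f=-(-\Delta)^{-1}Vf$, by Liouville's theorem. Iterating the preceding bounds gives
$$f=c_f|x|^{-1}+O(|x|^{-1-\delta}).$$
Rescaled interior estimates then show that $f\in\dot H^1$. Conversely, the same estimates show that a solution in $\dot H^1\subset L^6$ is $O(|x|^{-1/2})$.

*Resonant case.* Let $f\ne0$ be a real element of the kernel. Then $q[|f|]=0$, so $|f|$ is a solution, and it is strictly positive by Harnack's inequality. Hence the kernel is spanned by a single $f>0$.

Let $m(r)$ be $r$ times the mean of $f$ over $|x|=r$. Then $m>0$, $m\to c_f$ and $|m''|\le Cr^{-2-\delta}m$. If $c_f=0$, two integrations from infinity give $m(r)\le Cr^{-\delta}\sup_{r'\ge r}m(r')$, which is impossible. So we may normalize $c_f=1$.

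*Nonresonant case.* The operator $\xi\mapsto(-\Delta)^{-1}(V\xi)$ is compact on the space of continuous functions with norm $\sup(1+|x|)^\delta|\xi|$. By the above, $-1$ is not an eigenvalue. The Fredholm alternative gives a solution of $\xi=-(-\Delta)^{-1}\big(V(1+\xi)\big)$ in this space.

In both cases $\Delta\xi=Vf=O(|x|^{-2-\nu-\delta})$ away from $0$. Interior $W^{2,p}$ estimates on dyadic annuli, together with the regularity of $f$ near $0$, give (2.1). ∎

We write $V_\rho(x)=\rho^2V(\rho x)$, $f_\rho(x)=\rho^\nu f(\rho x)$ and $\xi_\rho(x)=\rho^\nu\xi(\rho x)$. Let $D=x\cdot\nabla_x$. Since $\delta<1/2$, for $\rho\ge1$ we have
$$|V_\rho|\le C\rho^{-\delta}|x|^{-2-\delta},\qquad\sum_{j=0}^2\|D^j\xi_\rho\|_{L^2(|x|<1)}+\big\||x|^\nu\nabla\xi_\rho\big\|_{L^2(|x|<1)}\le C\rho^{-\delta}. \tag{2.3}$$

## 3. The angular operator

Write $X=\rho\omega$, with $\rho=e^t$ and $\omega\in\mathbb S=S^5$. On $H^2(\mathbb S)$ define
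$$A_0=-\Delta_{\mathbb S}+4,\qquad A(t)=A_0+e^{2t}U(e^t\omega).$$
The collision sets $\Sigma_\alpha=\mathbb S\cap\{x_\alpha=0\}$ are disjoint 2-spheres. Let $\Sigma$ be their union. Near $\Sigma_\alpha$ we use the coordinates $x=x_\alpha$ and $\eta=\eta_\alpha=y_\alpha/|y_\alpha|$. In these coordinates,
$$\begin{gathered}d\omega=(1-|x|^2)^{1/2}dx\,d\eta,\qquad\Delta_{\mathbb S}=\Delta_x-D^2-4D+(1-|x|^2)^{-1}\Delta_\eta,\\|\nabla_{\mathbb S}w|^2=|\nabla_xw|^2-|Dw|^2+(1-|x|^2)^{-1}|\nabla_\eta w|^2.\end{gathered} \tag{3.1}$$
On $\Sigma_\beta$, for $\beta\ne\alpha$, we have $|x_\alpha|=\sin\theta_{\alpha\beta}$ and $\eta_\alpha=-\eta_\beta$.

### The limiting channels

Let $\mathcal C$ be the class of smooth functions on $\mathbb S\setminus\Sigma$ that near each $\Sigma_\alpha$ have the form
$$\psi=\frac{a_\alpha(|x|^2,\eta)}{|x|}+b_\alpha(x,\eta),\qquad a_\alpha,b_\alpha\text{ smooth}.$$
For $\psi\in\mathcal C$, the expression $A_0\psi$ is computed on $\mathbb S\setminus\Sigma$. It is $O(1/|x|)$, hence in $L^2$. Green's formula outside shrinking tubes around $\Sigma$ gives
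$$\langle A_0\psi,\tilde\psi\rangle-\langle\psi,A_0\tilde\psi\rangle=4\pi\sum_\alpha\int_{\Sigma_\alpha}\big(\bar b_\alpha\tilde a_\alpha-\bar a_\alpha\tilde b_\alpha\big)\,d\eta. \tag{3.2}$$
Call $\psi\in\mathcal C$ *admissible* if $b_\alpha|_{\Sigma_\alpha}=0$ for $\alpha\in\mathcal R$, and $a_\alpha\equiv0$ for $\alpha\notin\mathcal R$.

For a spherical harmonic $Y$ of degree $\ell$, put
$$G_\alpha^s[Y]=\frac{\varphi_{\ell,s}(\theta)}{\sin\theta\cos\theta}\,Y(\eta_\alpha),\qquad\sin\theta=|x_\alpha|.$$
By separation of variables, this function is smooth off $\Sigma_\alpha$ and is annihilated there by $A_0+s^2$. Splitting $\varphi_{\ell,s}$ into even and odd parts at $\theta=0$ shows that it lies in $\mathcal C$, with $a_\alpha=Y$ and $b_\alpha=\varphi_{\ell,s}'(0)Y$ on $\Sigma_\alpha$. In the sense of distributions, $A_0+s^2$ maps it to $4\pi Y\delta_{\Sigma_\alpha}$.

Angular momentum always refers to simultaneous rotations of the three particles.

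**Lemma 2.** *Let $s\ge0$ and let $w\in L^2(\mathbb S)$ have angular momentum $\ell$. Then $\langle w,(A_0+s^2)\psi\rangle=0$ for all admissible $\psi$ if and only if*
$$w=\sum_{\alpha\in\mathcal R}G^s_\alpha[Y_\alpha],\qquad Q_\ell(s)(Y_\alpha)_\alpha=(Y_\alpha)_\alpha, \tag{3.3}$$
*with spherical harmonics $Y_\alpha$ of degree $\ell$. Such a $w$ is admissible.*

*Proof.* Assume the orthogonality. The distribution $(A_0+s^2)w$ lies in $H^{-2}$ and is supported on $\Sigma$. In codimension three, such a distribution contains no normal derivatives of $\delta_\Sigma$. So it equals $4\pi\sum_\alpha Y_\alpha\delta_{\Sigma_\alpha}$. Each distribution $Y_\alpha$ has angular momentum $\ell$, and is therefore a spherical harmonic of degree $\ell$. Since $A_0+s^2$ is injective on distributions, $w=\sum_{\alpha=1}^3G^s_\alpha[Y_\alpha]$.

For a function of this form, (3.2) shows that the orthogonality is equivalent to two conditions: $Y_\alpha=0$ for $\alpha\notin\mathcal R$, and $b_\alpha|_{\Sigma_\alpha}=0$ for $\alpha\in\mathcal R$. When the first holds,
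$$(b_\alpha|_{\Sigma_\alpha})_{\alpha\in\mathcal R}=\hat Q_\ell(s)(Y_\alpha)_\alpha,\qquad\hat Q_\ell(s):=|\varphi'_{\ell,s}(0)|\,(Q_\ell(s)-1).$$
This proves both directions. ∎

**Lemma 3.** *Only finitely many $\ell$ are active. For each of them, $s_\ell$ is unique and $1$ is a simple eigenvalue of $Q_\ell(s_\ell)$. The value $\ell=0$ is active with $s_0>0$. For equal or nearly equal masses it is the only active value.*

*Proof.* By Sturm comparison, $k_{\ell,s}(\theta)$ decreases when the coefficient $s^2+\ell(\ell+1)/\cos^2\theta$ is increased. It also decreases in $\theta$, because both $\varphi_{\ell,s}(\theta)/(\pi/2-\theta)$ and $(\pi/2-\theta)/(\sin\theta\cos\theta)$ are nonincreasing. Explicitly,
$$k_{0,s}(\theta)=\frac{\sinh(s(\pi/2-\theta))}{s\cosh(\pi s/2)\sin\theta\cos\theta},\qquad\varphi_{1,0}(\theta)=1-\Big(\frac\pi2-\theta\Big)\tan\theta.$$
Hence $k_{\ell,s}(\theta)\le k_{0,\sqrt{s^2+\ell(\ell+1)}}(\theta)\to0$ as $\ell+s\to\infty$, and only finitely many $\ell$ are active. Moreover,
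$$k_{0,0}(\theta)>1,\qquad k_{1,0}(\pi/3)=\frac8{\sqrt3\,\pi}-\frac43<\frac12. \tag{3.4}$$
The first inequality shows that the top eigenvalue of $Q_0(s)$ equals $1$ at some $s>0$. The second shows that $\|Q_\ell(s)\|<1$ for all $\ell\ge1$ when every $\theta_{\alpha\beta}$ is close to $\pi/3$, its value for equal masses.

Next, the second largest eigenvalue of $Q_\ell(s)$ is always below $1$.

- If $|\mathcal R|=2$, it is negative.
- If $|\mathcal R|=3$ and $\ell$ is even, it is negative, since the trace is zero and the determinant is positive.
- If $|\mathcal R|=3$ and $\ell$ is odd, let $\alpha,\beta$ be the two lightest particles. Then $\theta_{\alpha\beta}\ge\pi/3$, and interlacing bounds the second eigenvalue by $k_{\ell,s}(\theta_{\alpha\beta})<1/2$.

Finally, take a real vector $z\neq0$ and a normalized $Y$, and put $w_s=\sum_{\alpha\in\mathcal R}z_\alpha G_\alpha^s[Y]$. By (3.2),
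$$4\pi\,z\cdot\big(\hat Q_\ell(s)-\hat Q_\ell(s')\big)z=(s'^2-s^2)\langle w_s,w_{s'}\rangle.$$
Letting $s'\to s$ shows that $\hat Q_\ell(s)$ is strictly decreasing in $s$. Its top eigenvalue therefore vanishes at most once. ∎

For active $\ell$, let $\mathcal M_\ell$ be the space of functions (3.3) with $s=s_\ell$. It is an irreducible $SO(3)$-module of dimension $2\ell+1$. Put $\mathcal M=\bigoplus\mathcal M_\ell\cong\mathbb C^M$, and let $S$ act as $s_\ell$ on $\mathcal M_\ell$. Then $A_0\psi=-S^2\psi$ for $\psi\in\mathcal M$. The function $\phi$ of Theorem A is a unit vector in $\mathcal M_0$.

### Approximation and a uniform gap

**Lemma 4.** *For each admissible $\psi$ there are $\psi_t\in H^2(\mathbb S)$, $t\ge0$, locally $H^2$ in $(t,\omega)$, such that*
$$\|\psi_t-\psi\|+\|\partial_t\psi_t\|+\|\partial_t^2\psi_t\|+\|A(t)\psi_t-A_0\psi\|\le Ce^{-\delta t}.$$

*Proof.* Let $\zeta$ be a smooth cutoff with small support that equals $1$ near $0$. Put $p_\alpha=\zeta(|x_\alpha|)a_\alpha$ for $\alpha\in\mathcal R$, and $p_\alpha=\zeta(|x_\alpha|)b_\alpha$ otherwise. With $\rho=e^t$, define
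$$\psi_t=\psi+\sum_\alpha p_\alpha\,\xi_{\alpha,\rho}(x_\alpha).$$
We work near one $\Sigma_\alpha$ and drop the index. Where $\zeta=1$, the function $\psi_t$ equals $af_\rho+b$ if $\nu=1$, and $bf_\rho$ if $\nu=0$. This gives the stated regularity. Since $\partial_t\xi_\rho=(\nu+D)\xi_\rho$, the first three bounds follow from (2.3).

Off $\Sigma$ we have $\Delta_x\xi_\rho=V_\rho f_\rho$. So (3.1) gives
$$(A_0+V_\rho)\psi_t-A_0\psi=V_\rho\big(\psi-p|x|^{-\nu}\big)-2\nabla_xp\cdot\nabla\xi_\rho+O\big(|\xi_\rho|+|D\xi_\rho|+|D^2\xi_\rho|\big).$$
By admissibility, $\psi-p|x|^{-\nu}=O(|x|)$. Also $\nabla_xp=O(|x|^\nu)$. By (2.3), every term is $O(\rho^{-\delta})$ in $L^2$. The remaining parts of $\rho^2U(\rho\omega)$ are uniformly $O(\rho^{-\delta})$ in this neighbourhood, and all of $\rho^2U(\rho\omega)$ is $O(\rho^{-\delta})$ outside the three neighbourhoods. ∎

**Lemma 5.** *We have $A(t)\ge-C$ for all $t\in\mathbb R$. If $t_n\to\infty$, $\|w_n\|=1$ and $\langle w_n,A(t_n)w_n\rangle$ is bounded above, then $(w_n)$ has a subsequence converging in $L^2(\mathbb S)$.*

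*Proof.* Let $q_\rho$ be the form of $-\Delta+V_\rho$, and let $w\in H^1(\mathbb R^3)$ be supported in $\{|x|<r\}$, where $r<1$. By (2.2) and scaling, $w=zf_\rho+w_1$ with $c\|\nabla w_1\|^2\le q_\rho[w]$.

In the resonant case, $|f_\rho|+|x||\nabla f_\rho|\le C/|x|$, and $\|f_\rho\|_{L^2(|x|<r)}\ge r^{1/2}$ for large $\rho$. Hardy's inequality then gives $|z|r^{1/2}\le\|w\|+2r\|\nabla w_1\|$. In the nonresonant case, $z=0$. In both cases, using Hardy's inequality again,
$$\big\||x|\nabla w\big\|+\big\||x|^{-1/4}w\big\|\le Cr^{-1/4}\|w\|+Cr^{3/4}\|\nabla w_1\|,$$
with $C$ independent of $r$. Fix $r$ small enough. Then, for all large $\rho$,
$$3\big\||x|\nabla w\big\|^2+\big\||x|^{-1/4}w\big\|^2\le q_\rho[w]+C\|w\|^2. \tag{3.5}$$

Now let $w$ be a function on $\mathbb S$ supported in $\{|x_\alpha|<r\}$, and put $\tilde w=(1-|x|^2)^{1/4}w$. By (3.1),
$$(1-|x|^2)^{1/2}|\nabla_{\mathbb S}w|^2\ge|\nabla_x\tilde w|^2-2|x|^2|\nabla_x\tilde w|^2-|\tilde w|^2+|\nabla_\eta\tilde w|^2.$$
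Apply (3.5) to $\tilde w(\cdot,\eta)$ and integrate in $\eta$. Away from $\Sigma$, the potential in $A(t)$ is bounded uniformly in $t$. The IMS localization formula with a fixed partition of unity therefore gives, for large $t$ and all $w\in H^2(\mathbb S)$,
$$\langle w,A(t)w\rangle+C\|w\|^2\ge c\int_{\mathbb S}\big(\mathsf d^2|\nabla_{\mathbb S}w|^2+\mathsf d^{-1/2}|w|^2\big),\qquad\mathsf d=\min_\alpha|x_\alpha|.$$
The first term gives compactness away from $\Sigma$, and the second prevents concentration at $\Sigma$. For $t$ bounded above, the lower bound on $A(t)$ is immediate. ∎

**Proposition 6.** *Let $P$ be the orthogonal projection onto $\mathcal M$, and let $C_0=1+\|S\|^2$. Then $A(t)+C_0P\ge c>0$ for all large $t$.*

*Proof.* Suppose not. By Lemma 5, there are $t_n\to\infty$ and normalized eigenvectors $w_n\to w$ of $A(t_n)+C_0P$ whose eigenvalues tend to some $-s^2\le0$. Testing against $\psi_{t_n}$ gives
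$$\langle w,(A_0+C_0P+s^2)\psi\rangle=0\quad\text{for all admissible }\psi.$$
Taking $\psi\in\mathcal M$ shows that $Pw=0$. Hence $\langle w,(A_0+s^2)\psi\rangle=0$ for all admissible $\psi$.

The admissible class is rotation invariant, so each angular momentum component of $w$ has the same property. Lemma 2 gives $w\in\mathcal M$. This contradicts $Pw=0$ and $\|w\|=1$. ∎

## 4. Zero-energy solutions

From now on, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb S)$, and a prime on a function denotes $\partial_t$. The substitution $\Psi=\rho^{-2}u(t,\omega)$ identifies $L^2(\mathbb R^6)$ with
$$\mathcal H=L^2(\mathbb R,e^{2t}dt;L^2(\mathbb S)),$$
and gives
$$H=e^{-2t}\mathcal L,\qquad\mathcal L=-\partial_t^2+A(t).$$
Since $C_c^\infty(\mathbb R^6\setminus\{0\})$ is a core, the domain of $H$ consists of all $u\in\mathcal H\cap H^2_{\rm loc}$ with $e^{-2t}\mathcal Lu\in\mathcal H$.

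Fix a smooth $\chi$ with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. Define $\Phi(t):\mathcal M\to L^2(\mathbb S)$ on a basis by $\Phi(t)\psi=\chi(t)\psi_t$. Then $\Phi=0$ for $t\le0$. If $\iota$ denotes the inclusion of $\mathcal M$, Lemma 4 gives
$$\|\Phi-\iota\|+\|\Phi'\|+\|\Phi''\|+\|A(t)\Phi+\Phi S^2\|\le Ce^{-\delta t}\qquad(t\ge0). \tag{4.1}$$
We have $\Phi\Phi^*\to P$ as $t\to\infty$, and $A(t)\ge3$ for very negative $t$. By Proposition 6, there are $c_0,T>0$ such that
$$A(t)\ge c_0-C\Phi(t)\Phi(t)^*-C1_{[-T,T]}(t)\qquad(t\in\mathbb R). \tag{4.2}$$

Let $\tau=-\partial_t^2-S^2$ act on $\mathcal M$-valued functions, and put $\mathcal Eg=\mathcal L\Phi g-\Phi\tau g$. By (4.1),
$$\begin{aligned}|\mathcal Eg|&\le C1_{t>0}\,e^{-\delta t}(|g|+|g'|),\\|\tau\Phi^*u-\Phi^*\mathcal Lu|&\le C1_{t>0}\,e^{-\delta t}(|u|+|u'|).\end{aligned} \tag{4.3}$$
The space $\mathcal N=\ker\tau$ has dimension $2M$. Its elements grow at most linearly, and only $0$ is square integrable on $(0,\infty)$. It carries the nondegenerate skew-Hermitian form
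$$W(g,\tilde g)=\langle g,\tilde g'\rangle-\langle g',\tilde g\rangle.$$

Fix $\gamma>0$ with $\gamma\le\delta/4$ and $\gamma^2\le c_0/2$. With $t_+=\max(t,0)$, define
$$\|u\|_\sigma^2=\int_{\mathbb R}e^{2\sigma t_+}|u|^2dt,\qquad\|u\|_{1,\sigma}=\|u\|_\sigma+\|u'\|_\sigma.$$
Let $L^2_\sigma$ be the space with norm $\|\cdot\|_\sigma$, and put
$$\mathcal D=\{u\in H^2_{\rm loc}:u,\mathcal Lu\in L^2_\gamma\},\qquad\mathcal Z=\{u\in L^2_{-\gamma}:\mathcal Lu=0\},\qquad\mathcal Z_0=\mathcal Z\cap\mathcal D.$$
By elliptic regularity, $\mathcal Z\subset H^2_{\rm loc}$, and $\mathcal D$ is complete in the graph norm.

**Lemma 7.** *Let $u\in H^2_{\rm loc}\cap L^2_{-\gamma}$.*

*(a) For $|\sigma|\le\gamma$,*
$$\|u\|_{1,\sigma}\le C\big(\|\mathcal Lu\|_\sigma+\|\Phi^*u\|_\sigma+\|1_{[-T,T]}u\|_0\big).$$

*(b) Let $0<\sigma\le\gamma$. If the right side below is finite, there is a unique $g_u\in\mathcal N$ with*
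$$\|1_{t>0}(\Phi^*u-g_u)\|_\sigma\le C_\sigma\big(\|\Phi^*\mathcal Lu\|_\sigma+\|1_{t>0}(|u|+|u'|)\|_{-2\gamma}\big).$$

*(c) If $u\in\mathcal Z$, then $u-\Phi g_u\in\mathcal D$.*

*Proof.* (a) Let $m(t)$ be real, Lipschitz and compactly supported. Integration by parts and (4.2) give
$$\int\Big(|(mu)'|^2+(c_0m^2-m'^2)|u|^2\Big)\le\int m^2\Big(|u||\mathcal Lu|+C|\Phi^*u|^2+C1_{[-T,T]}|u|^2\Big).$$
Since $u\in L^2_{-\gamma}$, a cutoff argument extends this to $m=\min(e^{\sigma t_+},ne^{-\gamma t_+})$. For this weight, $m'^2\le c_0m^2/2$. Apply the Cauchy–Schwarz inequality and let $n\to\infty$.

(b) Put $F=\tau\Phi^*u$. By (4.3) and $\sigma-\delta\le-2\gamma$, the norm $\|F\|_\sigma$ is bounded by a constant times the bracket on the right. Define $g_u$ by
$$\Phi^*u(t)-g_u(t)=-\int_0^\infty\frac{\sin(Sr)}S\,F(t+r)\,dr,$$
where $\sin(Sr)/S$ means $r$ on $\ker S$. Then $\tau g_u=0$. The kernel has norm at most $r$, so Young's inequality gives the estimate.

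(c) By (a) with $\sigma=-\gamma$, part (b) applies with $\sigma=\gamma$. Put $v=u-\Phi g_u\in L^2_{-\gamma}$. Both $\mathcal Lv=-\mathcal Eg_u$ and $\Phi^*v$ lie in $L^2_\gamma$. Now apply (a) with $\sigma=\gamma$. ∎

The next estimate requires decay of $\mathcal Lu$ only in the $M$ channels. Its other components are measured with a decreasing weight. This is what will rule out extra eigenvalues. For $0<\sigma\le\gamma$, set
$$\mathsf p_\sigma(u)=\|\Phi^*u\|_\sigma+\|u\|_{1,-\gamma},\qquad[F]_\sigma=\|\Phi^*F\|_\sigma+\|F\|_{-\gamma}.$$

**Lemma 8.** *For $u\in\mathcal D$,*
$$\inf_{z\in\mathcal Z_0}\mathsf p_\sigma(u-z)\le C_\sigma[\mathcal Lu]_\sigma.$$

*Proof.* For $u\in\mathcal D$ we have $g_u=0$. Combine Lemma 7(b) with Lemma 7(a) at the exponent $-\gamma$. The contribution of $t>R$ to the last term in (b) is at most $e^{-\gamma R}\|u\|_{1,-\gamma}$, and it can be absorbed when $R$ is large. Thus
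$$\mathsf p_\sigma(u)\le C_\sigma\big([\mathcal Lu]_\sigma+\|u\|_{H^1([-R,R]\times\mathbb S)}\big). \tag{4.4}$$

Suppose the lemma fails. Then there are $u_n\in\mathcal D$ at $\mathsf p_\sigma$-distance $1$ from $\mathcal Z_0$, with $\mathsf p_\sigma(u_n)\le2$ and $[\mathcal Lu_n]_\sigma\to0$. They are bounded in $H^2_{\rm loc}$. By Rellich's theorem and (4.4), a subsequence converges in the norm $\mathsf p_\sigma$ to some $u\in\mathcal Z$.

Since $\Phi^*u\in L^2_\sigma$, we have $g_u=0$. Lemma 7(c) gives $u\in\mathcal Z_0$, a contradiction. ∎

**Proposition 9.**

*(a) The space $\Lambda=\{g_u:u\in\mathcal Z\}$ is Lagrangian: it equals its $W$-orthogonal complement in $\mathcal N$.*

*(b) For $u\in\mathcal D$ and $0<\sigma\le\gamma$,*
$$-\int\langle u,\mathcal Lu\rangle\,dt\le C_\sigma[\mathcal Lu]_\sigma^2.$$

*Proof.* Let $u_j=\Phi g_j+v_j$ for $j=1,2$, with $g_j\in\mathcal N$ and $v_j\in\mathcal D$. Lemma 7(a) gives $\|v_j\|_{1,\gamma}<\infty$. Integrate by parts between endpoints tending to $\pm\infty$ along which $e^{\gamma t_+}(|v_j|+|v_j'|)\to0$. By (4.1),
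$$\int\big(\langle\mathcal Lu_1,u_2\rangle-\langle u_1,\mathcal Lu_2\rangle\big)dt=W(g_1,g_2). \tag{4.5}$$

(a) By (4.5) and Lemma 7(c), $W$ vanishes on $\Lambda\times\Lambda$.

Lemma 8 with $\sigma=\gamma$ and Lemma 7(a) give $\inf_{z\in\mathcal Z_0}\|u-z\|_\gamma\le C\|\mathcal Lu\|_\gamma$. Hence $\mathcal L:\mathcal D\to L^2_\gamma$ has closed range. The annihilator of this range in $L^2_{-\gamma}$ is contained in $\mathcal Z$.

Now let $g\in\mathcal N$ be $W$-orthogonal to $\Lambda$. By (4.5), $\mathcal L\Phi g\in L^2_\gamma$ annihilates $\mathcal Z$. So $\mathcal L\Phi g=\mathcal Lv$ for some $v\in\mathcal D$. Then $\Phi g-v\in\mathcal Z$, and hence $g\in\Lambda$.

(b) Let $z\in\mathcal Z_0$ and $v=u-z$. By (4.5) and (4.2),
$$\int\langle u,\mathcal Lu\rangle=\int\langle v,\mathcal Lv\rangle=\int\big(|v'|^2+\langle v,A(t)v\rangle\big)\ge-C\,\mathsf p_\sigma(v)^2.$$
Optimize over $z$ and use Lemma 8. ∎

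## 5. Comparison with a Bessel operator

### The model

Let $\mathcal H_{\mathcal M}=L^2(\mathbb R,e^{2t}dt;\mathcal M)\subset\mathcal H$. From now on, an unlabelled norm of a function is that of $\mathcal H$. In the variable $\rho$, the expression $e^{-2t}\tau$ is the one in Theorem C.

If $g$ and $e^{-2t}\tau g$ lie in $\mathcal H_{\mathcal M}$, then $g=g^0+g^1$, where
$$g^0\in\mathcal N,\qquad g^1(t)=-\int_0^\infty\frac{\sin(Sr)}S\,(\tau g)(t-r)\,dr.$$
Young's inequality gives, for every $t_1\le\infty$,
$$\big\|1_{t<t_1}e^{-t}\big(|g^1|+|(g^1)'|\big)\big\|_0\le2\,\big\|1_{t<t_1}e^{-2t}\tau g\big\|. \tag{5.1}$$

Each scalar component is a Bessel operator, in the limit circle case at $\rho=0$ and the limit point case at $\infty$. Up to sign, the boundary form is $W(g^0,\tilde g^0)$. By standard Sturm–Liouville theory, the self-adjoint realizations correspond to the Lagrangian subspaces of $\mathcal N$, and they have essential spectrum $[0,\infty)$. **Let $B$ be the realization with boundary condition $g^0\in\Lambda$.**

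Consider a single channel with $s>0$. A Lagrangian line is spanned by $\sin(s(t-t_0))$ for some real $t_0$. The decaying solution at energy $-\kappa^2$ is $K_{is}(\kappa e^t)$. By [16, 10.45.7], its part $g^0$ is a nonzero multiple of
$$\sin\big(s(t+\ln(\kappa/2))-\arg\Gamma(1+is)\big).$$
The negative eigenvalues are therefore simple, and they are exactly
$$-4\exp\Big(-2t_0+\frac2s\arg\Gamma(1+is)-\frac{2\pi n}s\Big),\qquad n\in\mathbb Z. \tag{5.2}$$
For $s=0$, the expansion $K_0(\kappa e^t)=-t-\ln\kappa+\text{const}+o(1)$ as $t\to-\infty$ shows that there is at most one negative eigenvalue.

In general, the resolvent of $B$ differs from that of a direct sum of scalar realizations by an operator of rank at most $M$. Write $n_B(I)$ and $n_H(I)$ for the ranks of the spectral projections. Then, uniformly in $a\ge b>0$,
$$n_B([-a,-b])=\frac{\operatorname{tr}S}{2\pi}\ln\frac ab+O(1). \tag{5.3}$$

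### Approximate intertwining

For small $\kappa>0$, put
$$L=\ln(1/\kappa),\qquad\Pi=1_{t>L/2},\qquad I_\kappa=[-\tfrac32\kappa^2,-\tfrac12\kappa^2].$$
Define $J_\kappa=\Phi\Pi:\mathcal H_{\mathcal M}\to\mathcal H$. Its norm is bounded uniformly in $\kappa$.

Suppose $g\in\operatorname{dom}B$ and $\|g\|+\kappa^{-2}\|Bg\|\le3$. By (5.1), both $g$ and $g^1$ are $O(\kappa)$ in $L^2([L-1,L],dt)$. The same then holds for $g^0$. Since $\mathcal N$ is finite dimensional and translation invariant,
$$|g^0(t)|+|(g^0)'(t)|\le C\kappa(1+|t-L|). \tag{5.4}$$
Together with (5.1), this gives
$$\|(1-\Pi)g\|\le CL\kappa^{1/2}. \tag{5.5}$$

**Proposition 10.** *For small $\kappa$,*
$$\big\|(\kappa^{-2}H-i)^{-1}J_\kappa-J_\kappa(\kappa^{-2}B-i)^{-1}\big\|\le CL\kappa^\gamma.$$

*Proof.* Let $R_B=(\kappa^{-2}B-i)^{-1}$. Applying (5.5) to the images of unit vectors under $R_B$ and $R_B^*$ gives
$$\|(1-\Pi)R_B\|+\|R_B(1-\Pi)\|\le CL\kappa^{1/2}. \tag{5.6}$$
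Take $F=\Pi F$ with $\|F\|\le1$, and put $g=R_BF$. Then $(1-\Pi)Bg=i\kappa^2(1-\Pi)g$. So the left side of (5.1) is $O(L\kappa^{5/2})$ for $t_1=L/2$, and $O(\kappa^2)$ for $t_1=\infty$. Splitting at $t=L/2$ and using (4.3),
$$\|e^{-t}\mathcal Eg^1\|_0\le C\big(L\kappa^{5/2}+\kappa^{2+\delta/2}\big). \tag{5.7}$$

Fix, independently of $\kappa$, a linear map $\Lambda\ni g^0\mapsto v\in\mathcal D$ such that $\Phi g^0+v\in\mathcal Z$. Then $\mathcal Lv=-\mathcal Eg^0$. Also $\|v\|_{1,\gamma}\le CL\kappa$, by (5.4) at $t=0$. Define
$$u=\Phi g+\chi_Lv,\qquad\chi_L(t)=1-\chi(t-L).$$
We have $\|u-\Phi g\|\le Ce^{(1-\gamma)L}\|v\|_\gamma\le CL\kappa^\gamma$. Moreover,
$$\mathcal Lu-\Phi\tau g=\mathcal Eg^1+(1-\chi_L)\mathcal Eg^0-(2\chi_L'v'+\chi_L''v).$$
Multiply by $e^{-t}$ and take the norm $\|\cdot\|_0$. The first term is bounded by (5.7). The second is $O(\kappa^{2+\delta})$, by (4.3) and (5.4). The third is supported in $[L,L+1]$ and is $O(L\kappa^{2+\gamma})$.

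Thus $u\in\operatorname{dom}H$ and $\|Hu-\Phi Bg\|\le CL\kappa^{2+\gamma}$. It follows that $(\kappa^{-2}H-i)u=\Phi F+O(L\kappa^\gamma)$. Since $\|(\kappa^{-2}H-i)^{-1}\|\le1$,
$$(\kappa^{-2}H-i)^{-1}\Phi F=\Phi R_BF+O(L\kappa^\gamma).$$
Finally, (5.6) lets us replace $R_B\Pi$ by $\Pi R_B$. ∎

### No bound states are missed

**Proposition 11.** *For small $\kappa$:*

*(a) $\|J_\kappa g\|\ge\frac12\|g\|$ for all $g\in\operatorname{Ran}1_{I_\kappa}(B)$;*

*(b) $\|J_\kappa^*w\|\ge c\,\kappa^{\gamma/4}\|w\|$ for all $w\in\mathcal F:=\operatorname{Ran}1_{I_\kappa}(H)$.*

*Proof.* (a) By (5.5) and (4.1),
$$\|J_\kappa g-g\|\le C\big(L\kappa^{1/2}+\kappa^{\delta/2}\big)\|g\|. \tag{5.8}$$

(b) We first show that
$$\|\rho^jw\|\le C\kappa^{-j}\|w\|\qquad(w\in\mathcal F,\ 0\le j\le3). \tag{5.9}$$
By Hölder's inequality it suffices to treat integer $j$, which we do by induction. Let $m=\min(\rho,n)^j$, and let $\Theta$ be the supremum of $\|mw\|$ over unit vectors $w\in\mathcal F$.

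Lemma 5 gives $H\ge-C\rho^{-2}$ as forms. Hence, by the IMS formula and the induction hypothesis, a unit vector $w\in\mathcal F$ satisfies
$$\operatorname{Re}\langle m^2w,Hw\rangle_{\mathcal H}\ge-C\|\rho^{j-1}w\|^2\ge-C\kappa^{2-2j}.$$
The vector $(H+\kappa^2)w$ lies in $\mathcal F$ and has norm at most $\kappa^2/2$. Therefore
$$\kappa^2\|mw\|^2\le\tfrac12\kappa^2\Theta^2+C\kappa^{2-2j}.$$
Taking the supremum over $w$ and letting $n\to\infty$ proves (5.9).

Now let $w\in\mathcal F$ be a unit vector, and put $u=\kappa^2(H|_{\mathcal F})^{-1}w$. Then $\mathcal Lu=\kappa^2e^{2t}w$. Hardy's inequality in $\mathbb R^6$ and (5.9) show that $u\in\mathcal D$. Proposition 9(b) with $\sigma=\gamma/8$ gives
$$\tfrac23\kappa^2\le-\langle u,Hu\rangle_{\mathcal H}\le C\kappa^4\big(\|\rho^{1+\sigma}\Phi^*w\|+\|\rho^{1-\gamma}w\|\big)^2.$$
Here $\|\rho^{1-\gamma}w\|\le C\kappa^{-1+\gamma}$ and $\|\rho^{1+\sigma}(1-\Pi)\Phi^*w\|\le C\kappa^{-(1+\sigma)/2}$. Both are $o(\kappa^{-1})$. Since $J_\kappa^*=\Pi\Phi^*$, the Cauchy–Schwarz inequality and (5.9) give
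$$c\kappa^{-2}\le\|\rho^{1+\sigma}J_\kappa^*w\|^2\le C\|J_\kappa^*w\|\,\|\rho^{2+2\sigma}w\|\le C\kappa^{-2-2\sigma}\|J_\kappa^*w\|.$$
As $2\sigma=\gamma/4$, this proves (b). ∎

## 6. Proofs of the theorems

We use a variant of the Davis–Kahan estimate [4].

**Lemma 12.** *Let $T_1,T_2$ be self-adjoint and $J$ bounded. Suppose that*
$$\|(T_1-z)^{-1}J-J(T_2-z)^{-1}\|\le\varepsilon$$
*for $z=i$ or for $z=-i$. Let $I\subset[-\frac32,-\frac12]$ be a closed interval, and let $I^d$ be its closed $d$-neighbourhood, where $0<d\le1$. Then*
$$\|1_{\mathbb R\setminus I^d}(T_1)\,J\,1_I(T_2)\|\le7\varepsilon/d.$$

*Proof.* Write $I=[\mu-l,\mu+l]$, and let $Y$ be the operator to be estimated. Multiply the resolvent difference on the right by $(T_2-z)1_I(T_2)$, which has norm at most $2$. Multiply it on the left by $(T_1-z)(T_1-\mu)^{-1}1_{\mathbb R\setminus I^d}(T_1)$, which has norm at most $1+2/(l+d)$. The product is $(T_1-\mu)^{-1}Y(T_2-\mu)-Y$. Hence
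$$\|Y\|\le\frac l{l+d}\|Y\|+2\varepsilon\Big(1+\frac2{l+d}\Big).$$
This gives $d\|Y\|\le2\varepsilon(l+d+2)\le7\varepsilon$. ∎

### Proof of Theorem C

Apply Lemma 12 to Proposition 10 and to its adjoint, with $d=\kappa^{\gamma/2}$. The resulting bound $CL\kappa^{\gamma/2}$ is smaller than both lower bounds in Proposition 11 when $\kappa$ is small.

Let $I\subset I_\kappa$ be a closed interval, and let $I^+$ be its closed $\kappa^{2+\gamma/2}$-neighbourhood. Then $1_{I^+}(H)J_\kappa$ is injective on $\operatorname{Ran}1_I(B)$, and $1_{I^+}(B)J_\kappa^*$ is injective on $\operatorname{Ran}1_I(H)$. Thus
$$n_B(I)\le n_H(I^+),\qquad n_H(I)\le n_B(I^+). \tag{6.1}$$

By (5.3), $n_B(I_\kappa)$ is bounded uniformly in $\kappa$. We can therefore choose $\lambda_1<\lambda_2<\dots<0$ such that, for a small $c>0$,
$$\tfrac23\le\lambda_{j+1}/\lambda_j\le\tfrac34,\qquad\operatorname{dist}(\lambda_j,\operatorname{spec}B)\ge c|\lambda_j|.$$
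Take $j$ large and $\kappa^2=|\lambda_j|$. By the second inequality in (6.1), $H$ has no spectrum within $c\kappa^2/3$ of $\lambda_j$ or $\lambda_{j+1}$. The two inequalities then show that $H$ and $B$ have equally many eigenvalues in $[\lambda_j,\lambda_{j+1}]$.

Applying (6.1) to the intervals $[\lambda_j,E]$, with $E\le\lambda_{j+1}$, shows that corresponding eigenvalues differ by at most $\kappa^{2+\gamma/2}$. This proves the matching, with $\epsilon=\gamma/4$ and $\lambda=\lambda_j$ for one large $j$.

Since $H$ has finitely many eigenvalues below $\lambda$, formula (1.3) follows from (5.3). ∎

### Symmetry sectors

Let $\mathcal G$ be a compact group, generated by rotations and by permutations of particles of equal mass, that preserves $U$ and $\mathcal R$. It commutes with $A(t)$, and it acts on $\mathcal M$ commuting with $S$.

Averaging $\Phi(t)$ over $\mathcal G$ preserves (4.1) and (4.2), so we may take $\Phi$ equivariant. Then $\Lambda$ is invariant, $B$ commutes with $\mathcal G$, and $J_\kappa$ is equivariant. The injections that give (6.1) respect isotypic components. Hence **the matching in Theorem C holds in each isotypic component of $\mathcal G$.**

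### Proof of Theorem B

Take $\mathcal G=SO(3)$. For inactive $\ell$, the model has no component of angular momentum $\ell$. So $H$ has no eigenvalue of that type in $(\lambda,0)$.

For active $\ell$, the corresponding component of $\mathcal N$ is $\mathcal M_\ell\otimes\mathbb C^2$, where $\mathbb C^2$ is the space of scalar solutions of $g''+s_\ell^2g=0$. By Schur's lemma, the component of $\Lambda$ is $\mathcal M_\ell$ tensored with a Lagrangian line. In this sector, $B$ is therefore the sum of $2\ell+1$ copies of one scalar realization.

If $s_\ell>0$, its eigenvalues are given by (5.2), and the matching gives the stated asymptotics. A shift of the index is absorbed in $c_\ell$. If $s_\ell=0$, the sector contains only finitely many negative eigenvalues. ∎

### Proof of Theorem A

Here $\mathcal M=\mathbb C\phi$. Theorem C and (5.2) give the asymptotics of $E_n$, where the $-\kappa_n^2$ are the eigenvalues of $B$, suitably indexed.

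Since $\int_0^\infty K_{is}(\rho)^2\rho\,d\rho=\pi s/(2\sinh\pi s)$, a normalized eigenvector of $B$ is
$$g_n=\Big(\frac{2\sinh\pi s_0}{\pi s_0}\Big)^{1/2}\kappa_nK_{is_0}(\kappa_ne^t)\,\phi.$$
Apply Lemma 12 with $\kappa=\kappa_n$, $I=\{-1\}$ and a small fixed $d$. For large $n$, the only spectrum of $\kappa_n^{-2}H$ in $I^d$ is the simple eigenvalue $\kappa_n^{-2}E_n$. Hence $J_{\kappa_n}g_n$ lies within $C\kappa_n^\gamma\ln(1/\kappa_n)$ of the line $\mathbb C\Psi_n$.

By (5.8), the same holds for $g_n$. Choosing the phase of $\Psi_n$ and returning to $L^2(\mathbb R^6)$ gives the eigenfunction estimate.

For identical particles, $\phi$ is a multiple of $\sum_\alpha G_\alpha^{s_0}[1]$, which is permutation symmetric. The bosonic statement follows by taking $\mathcal G$ to be the permutation group. ∎

**Remark.** The proof identifies the three-body parameter $\kappa_*$. In the setting of Theorem A, Proposition 9(a) gives a zero-energy solution with leading behaviour $\rho^{-2}\sin(s_0\ln(\rho/R_0))\,\phi(\omega)$, in the sense of Lemma 7(c). The length $R_0$ is unique up to powers of $e^{\pi/s_0}$. By (5.2), up to the same ambiguity,
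$$\kappa_*=\frac2{R_0}\exp\Big(\frac{\arg\Gamma(1+is_0)}{s_0}\Big).$$
For given masses and $\mathcal R$, the asymptotic spectrum thus depends on the potentials only through $R_0$.
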